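\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,latexsym}
\usepackage{fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\A}{{\bf A}}
\newcommand{\kk}{{\bf k}}
\newcommand{\qq}{{\bf q}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}

\begin{document}

\title{Unramified computations derived from elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider global integrals which pair a cusp form with a Fourier coefficient of an Eisenstein series, attached to an even nilpotent orbit of a split group. Under a geometric uniqueness condition on the open orbit, and a connectedness condition, we prove that the unramified local integral is always a finite product of $L$-factors, divided by the normalizing factors. No case by case computation is used. The proof transfers the integral to the function field of an elliptic curve, where the functional equation of the Eisenstein series forces this shape. We then apply the result to doubling integrals.
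\end{abstract}

\maketitle

\section{Introduction}
The doubling integral of Piatetski-Shapiro and Rallis \cite{PS-R} for $Sp_{2k}$ is analyzed in two steps. An unfolding shows that it is Eulerian. A local computation then shows that its factor at an unramified place is
\begin{equation}\label{int0}
\frac{L(\pi_v,s+\frac12)}{\zeta_v(s+k+\frac12)\prod_{i=0}^{k-1}\zeta_v(2s+2i+1)}.
\end{equation}
The denominator is the normalizing factor of the Eisenstein series. The same two steps appear in the later doubling constructions \cite{G-H}, \cite{C-F-G-K}, and in many other integrals of the form
\begin{equation}\label{int1}
\int\limits_{G(F)\backslash G(\A)}\ \int\limits_{U(F)\backslash U(\A)}\varphi_\pi(g)E(ug)\psi^{-1}(\ell(u))\,du\,dg.
\end{equation}
Here $F$ is a number field, $E$ is an Eisenstein series on a group $H$, the pair $(U,\ell)$ defines a Fourier coefficient on $H$, and $\varphi_\pi$ is a cusp form on a group $G$ which stabilizes this coefficient.

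Ginzburg and Soudry \cite{G-S} ask why so many integrals of this kind exist, and how they can be found. They derive a number of them from the doubling integral, whose unramified computation is taken as given. Behind their questions lies another one. Uniqueness of a model explains why an integral is Eulerian, but gives no reason for the Euler factor to be an $L$-factor. This is usually checked one integral at a time. See \cite{Y} for the integral proposed in \cite{G-S}, and \cite{Lo} for a recent example.

In this paper we prove that the second step cannot fail. Let $H$ be split and semisimple, let $(U,\ell)$ be attached to an even nilpotent element $e$, and let $G$ be a split semisimple subgroup centralizing an $\mathfrak{sl}_2$-triple through $e$. Suppose that the unramified components of $E$ are induced from characters of a parabolic subgroup $P$. Since $P$ is arbitrary, this includes Eisenstein series built from cusp forms or from Speh representations. Let $\bar P$ be opposite to $P$.

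Let $B=TN$ be a Borel subgroup of $G$ and let $Q$ be $P$ or $\bar P$. In Sec.~\ref{adm} we define when the pair $\sigma=(B,Q)$ is {\sl admissible}. Roughly, $BU$ has an open orbit in $Q\backslash H$ whose stabilizer is a fixed torus $S\subset T$, the model given by the open $GU$-orbit is unique in the sense of Bruhat theory, and a Springer fiber is connected. No assumption is made on the other $GU$-orbits. To $\sigma$ we attach the unramified open orbit integral $J_\sigma$. For $S=1$ it is
$$
J_\sigma=\int\limits_{G(F_v)}\int\limits_{U(F_v)}f_B(g)f_Q(xug)\psi_v^{-1}(\ell(u))\,du\,dg,
$$
where $f_B,f_Q$ are the normalized unramified sections and $x$ represents the open orbit. It is a series in monomials $z^\gamma$ in the Satake parameters of the two sections, with $\gamma$ in a lattice $\Lambda$. Let $d_B,d_Q$ be the local normalizing factors \eqref{norm}, and let $W_0$ be the stabilizer of $S$ in the Weyl group of $G$. We prove

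\begin{theorem}\label{th1}
Assume that there are admissible pairs $(B,P)$ and $(B',\bar P)$, and that $W_0$ fixes no nonzero element of $X_*(T/S)$. (The latter is automatic for $S=1$.) Then for almost all places $v$, with residue field of order $q$, and every admissible pair $\sigma=(B,Q)$,
\begin{equation}\label{int2}
J_\sigma=\frac{1}{d_B\,d_Q}\prod_{\gamma\in\Lambda,\ c\in\C^*}(1-cz^\gamma)^{-m_\sigma(\gamma,c)}.
\end{equation}
The $m_\sigma(\gamma,c)$ are non-negative integers, almost all zero, with the following properties.
\begin{enumerate}
\item The $\gamma$ which occur lie in a finite set independent of $v$. Each $c$ which occurs is a root of unity times a rational power of $q$.
\item The function $m_\sigma(\gamma,c)+m_\sigma(-\gamma,(qc)^{-1})$ is independent of $\sigma$. In particular, it is $W_0$-invariant.
\end{enumerate}
\end{theorem}

For $S=1$, part (2) says that the product in \eqref{int2} is one half of a product of $L$-factors of virtual representations of the dual group of $G$. Roots of unity cannot be avoided. For trivial $G$, they occur in the Fourier coefficients on $G_2$ computed by Jiang and Rallis \cite{J-R}, which involve zeta functions of cubic fields.

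For doubling integrals the uniqueness condition holds automatically, and we obtain the local factor itself. Suppose that $G=G_1\times G_1$, and that $Qx$ has an open $GU$-orbit, with stabilizer the diagonal copy of $G_1$. For an unramified representation $\pi$ of $G_1(F_v)$, with Satake parameter $t_\pi$ and spherical function $\omega_\pi$, put
\begin{equation}\label{int3}
Z_Q(\pi)=\int\limits_{G_1(F_v)}\int\limits_{U(F_v)}f_Q(xu(1,g))\psi_v^{-1}(\ell(u))\omega_\pi(g)\,du\,dg.
\end{equation}

\begin{theorem}\label{th2}
Assume that for $Q=P$ and $Q=\bar P$ there is such an open orbit, and that the connectedness condition (C) of Sec.~\ref{adm} holds. Then, for almost all $v$,
\begin{equation}\label{int4}
Z_P(\pi)=\frac1{d_P}\prod_{\nu,c}\det\left(1-cz^\nu\rho_{\nu,c}(t_\pi)\right)^{-1}.
\end{equation}
The product is finite, $z^\nu$ is a nontrivial monomial in the parameters of $f_P$, and $c$ is as in Theorem \ref{th1}. Each $\rho_{\nu,c}$ is a virtual representation of the dual group of $G_1$ with non-negative weight multiplicities. The formula for $Z_{\bar P}$ is obtained by replacing $d_P$ with $d_{\bar P}$ and $(\nu,c,\rho_{\nu,c})$ with $(-\nu,(qc)^{-1},\rho_{\nu,c}^\vee)$.
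\end{theorem}

The factor \eqref{int3} is the scalar which appears at an unramified place in the basic identity of \cite{G-S}. Hence it is inherited by the integrals derived from that identity, whether or not their model is unique.

The closest earlier results are those of Sakellaridis \cite{Sa} on homogeneous spherical varieties, and of Sakellaridis and Wang \cite{S-W}. The latter prove a product formula of the type \eqref{int2} for a class of singular affine spherical varieties, in equal characteristic and without an additive character, using perverse sheaves. The case $e=0$, $S=1$ of Theorem \ref{th1} overlaps with their work. The main point here is to allow a Fourier coefficient together with an arbitrary parabolic subgroup, as in \cite{C-F-G-K}. Formulas of this shape are in the spirit of the conjectures of \cite{BZ-S-V}.

Our results fall short of a complete explanation. We do not prove that the virtual representations are genuine, and we do not determine how the factors vary with $v$. Theta functions and covering groups are not treated, and neither are New Way integrals which do not come from a doubling integral.

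The idea of the proof is simple. Any series with constant term one is an infinite product of binomials. Over the function field of an elliptic curve, the Euler product of such a binomial is either $1$ or the zeta function of the curve, and by choosing the inducing characters we can keep one direction $\gamma$ at a time. The functional equations eliminate almost all directions. A negative exponent would create a pole which moves with the curve, and Eisenstein series, once normalized, have no such poles. Factoring Euler products in this way goes back to Estermann \cite{E}. Determining local factors from global identities over function fields is familiar from multiple Dirichlet series \cite{D-P}.

In Section \ref{notation} we define the local integrals and pass to positive characteristic. In Section \ref{basic} we prove the global identity that we need, and in Section \ref{proof} we deduce Theorem \ref{th1}. The last section contains the proof of Theorem \ref{th2} and two examples.

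\section{Notations and Preliminaries}\label{notation}
\subsection{Some General Notations}
Let $H$ be a split connected semisimple group over $F$, and let $e\in\mathfrak h(F)$ be nilpotent. Fix an $\mathfrak{sl}_2$-triple in which $e$ has weight $-2$. We assume that its neutral element is twice a cocharacter $h_e$ of $H$. For adjoint $H$ this just means that $e$ is even. Let $U$ be the unipotent subgroup on which $h_e$ has positive weights, and let $\ell(u)=\langle e,\log u\rangle$, using the Killing form. We allow $e=0$, in which case $U=1$.

Let $G\subset H$ be a split connected semisimple subgroup, possibly trivial, which centralizes the triple. Fix a split maximal torus $T$ of $G$ and a subtorus $S$. For a Borel subgroup $B=TN$, put $V=NU$ and $R=TV$. We extend $\ell$ to a homomorphism $GU\to\mathbb G_a$, trivial on $G$.

Let $L=P\cap\bar P$ and denote
$$
\Lambda_L=\mathrm{Hom}(X^*(L),\Z),\qquad \tilde\Lambda=X_*(T)\oplus\Lambda_L,\qquad \Lambda=X_*(T/S)\oplus\Lambda_L.
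$$
Let $Q\in\{P,\bar P\}$ and $X=Q\backslash H$. For $y=Qh\in X$, we write $R_y,V_y$ for the stabilizers. A cocharacter of $R_y$ projects to an element $\lambda\in X_*(T)$. Its conjugate by $h$ is a cocharacter of $Q$, and so defines $\nu\in\Lambda_L$. The image of $(\lambda,\nu)$ in $\Lambda$ is called the {\sl type} of the cocharacter.

\subsection{Admissible Pairs}\label{adm}
Call a geometric point $y\in X$ {\sl negligible} if $\ell$ is nontrivial on $V_y$, or if $R_y$ has a cocharacter of nonzero type. These are the points whose orbits contribute nothing, in Bruhat theory, for characters in general position. The pair $\sigma=(B,Q)$ is {\sl admissible} if it satisfies the following conditions.
\begin{itemize}
\item[(C)] The variety of conjugates of $Q$ whose nilradical contains $e$ is geometrically connected.
\item[(A1)] There is $x\in H(F)$ such that $Qx$ has an open $R$-orbit, with stabilizer $S$.
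\item[(A2)] The cocharacters of $S=R_{Qx}$ have type zero, and the sum of the roots of $B$ is trivial on $S$.
\item[(A3)] Every point of $QxGU$ outside $QxR$ is negligible.
\end{itemize}
Condition (C) always holds if $e=0$ or if $Q$ is a Borel subgroup. For $S=1$, condition (A1) implies the dimension equation of \cite{G} for generic $\pi$. The group $W_0$ acts on the finite set of admissible pairs by conjugating $B$.

The proof of the next lemma uses a moment map argument of the kind introduced by Knop \cite{Kn}.

\begin{lemma}\label{lem1}
If $\sigma$ is admissible, then every point of $X$ outside $QxR$ is negligible.
\end{lemma}
\begin{proof}
We work over an algebraically closed field. View $T^*X$ as the set of pairs $(y,\varphi)$, where $\varphi\in\mathfrak h^*$ vanishes on the Lie algebra of the stabilizer of $y$ in $H$. Let $\mathcal Z\subset T^*X$ be defined by $\varphi|_{\mathfrak u}=d\ell$. By \cite{G-G}, Lemma 2.1, $\mathcal Z$ is the product of $U$ and the inverse image in $T^*X$ of the Slodowy slice at $e$. This inverse image is smooth by transversality, and is proper over the slice. The action of $\mathbb G_m$ which contracts the slice to $e$ lifts to it, so each of its connected components meets the fiber over $e$. By (C), $\mathcal Z$ is irreducible. Since $U$ acts freely on $QxR$,
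$$
\dim\mathcal Z=2\dim X-\dim U=\dim X+\dim N+\dim T/S.
$$

Suppose that $y$ is not negligible. Regard $\mu\in(\mathfrak t/\mathfrak s)^*$ as a character of $\mathfrak r$. Then $\mu+d\ell$ vanishes on $\mathfrak r_{y'}$ for all $y'\in yR$. By (A2) no coroot of $G$ lies in $\mathfrak s$, so a general $\mu$ is regular. Consider
$$
\mathcal Y=\{(y',\varphi)\in T^*X\ :\ y'\in yR,\ \ \varphi|_{\mathfrak r}=\mu+d\ell\ \text{ for a regular }\mu\in(\mathfrak t/\mathfrak s)^*\}.
$$
For fixed $y'$ and $\mu$, the $\varphi$ form a translate of the conormal space of $yR$. Hence $\dim\mathcal Y=\dim X+\dim T/S$. For such $\varphi$, the restriction $\varphi|_{\mathfrak g}$ is regular semisimple, so it vanishes on the nilradicals of only finitely many Borel subalgebras. Therefore $\mathcal Y\times^BG\to\mathcal Z$ has finite fibers. Comparing dimensions, its image is dense. Thus $y\in QxGU$, and (A3) gives $y\in QxR$.
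\end{proof}

At the generic point of a subvariety of $X$, the maximal tori of $R_y$ are split and are conjugate under $V$ to subtori of $T$. By Lemma \ref{lem1} and Noetherian induction, the complement of $QxR$ is therefore a finite union of locally closed strata $Y$ with the following properties. Over $Y$, the groups $V_y$ are the exponentials of the fibers of a subbundle of $\mathfrak v$. Moreover, one of the following holds.
\begin{itemize}
\item[(a)] The form $d\ell$ is nonzero on each fiber of this subbundle.
\item[(b)] There are a morphism $u:Y\to V$ and a fixed $(\lambda,\nu)\in\tilde\Lambda$, with nonzero image in $\Lambda$, such that $\lambda$ fixes each point $y\,u(y)$ and defines there the element $\nu$.
\end{itemize}
Fix such strata for all admissible pairs. Let $\Xi\subset\Lambda\setminus\{0\}$ consist of the images of the pairs $(\lambda,\nu)$ in (b), of the coroots of $G$, and of the coroots of $H$ which are not coroots of $L$. This is a finite set.

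Let $\OO$ be the ring of integers of $F$ with finitely many primes inverted. We invert enough primes so that all the data above, and those in the proof of Lemma \ref{lem2}, extend over $\OO$ with the same properties.

\subsection{The Local Integrals}
Let $\kk$ be a non-Archimedean local field, of any characteristic, whose ring of integers $\mathfrak o$ is an $\OO$-algebra. Let $q$ be the order of its residue field, and let $\psi$ be a character of $\kk$ of conductor $\mathfrak o$. All Haar measures give volume one to the $\mathfrak o$-points.

For $h=p\kappa$, with $p\in Q(\kk)$ and $\kappa\in H(\mathfrak o)$, define $\nu(h)\in\Lambda_L$ by $\langle\omega,\nu(h)\rangle=\mathrm{val}\,\omega(p)$, for $\omega\in X^*(L)$. Put $f_Q(h)=\delta_Q^{1/2}(p)z^{\nu(h)}$. Define $\lambda(a)\in X_*(T)$, for $a\in T(\kk)$, and the function $f_B$ on $G(\kk)$ in the same way. Set
\begin{equation}\label{loc1}
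J_\sigma=\int\limits_{S(\kk)\backslash T(\kk)}\ \int\limits_{V(\kk)}f_Q(xua)\psi^{-1}(\ell(u))\delta_B^{-1/2}(a)z^{\lambda(a)}\,du\,da,
\end{equation}
with exponents taken in $\Lambda$. By (A2), the inner integral is invariant under $S(\kk)$. We regard \eqref{loc1} as a formal series. Two integral choices of $x$ differ by elements of $Q(\mathfrak o)$ and $R(\mathfrak o)$, and so give the same series. Hence $J_{w\sigma}=wJ_\sigma$, for $w\in W_0$.

In the dual Lie algebra, the nilradical $\hat{\mathfrak u}_Q$ is graded by $\Lambda_L$. Decompose each graded piece into irreducible modules for the principal $\mathfrak{sl}_2$ of the dual group of $L$. The normalizing factor is
\begin{equation}\label{norm}
d_Q=\prod\left(1-q^{-(n+1)/2}z^\nu\right)^{-1},
\end{equation}
with one factor for each irreducible summand, of dimension $n$ and degree $\nu$. Similarly, $d_B=\prod_{\alpha}(1-q^{-1}z^{\check\alpha})^{-1}$, over the roots of $B$. Denote $J^*_\sigma=d_Bd_QJ_\sigma$.

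We say that $\nu$ is {\sl $Q$-positive} if $\langle\omega,\nu\rangle\ge0$ for all $Q$-dominant $\omega\in X^*(L)$.

\begin{lemma}\label{lem2}
There are integral linear forms $l_0,\dots,l_n$ on $\Lambda$, depending only on $\sigma$, with the following properties.
\begin{enumerate}
\item The part of the domain of \eqref{loc1} on which $l_0$ of the exponent is bounded is compact. The constant term of $J^*_\sigma$ is $1$, and all its other exponents satisfy $l_0>0$ and $l_1,\dots,l_n\ge0$.
\item If $l_1,\dots,l_n$ are non-negative on $(0,\nu)$, then $\nu$ is $Q$-positive.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Delta$ be a nonzero regular function on $H$ such that $\Delta(phr)=\omega(p)\Delta(h)\theta(r)$, for $p\in Q$, $r\in R$. Then $\Delta(x)\ne0$, and $\theta$ is trivial on $S$ by (A2). The character $\omega$ is antidominant, and $\theta$ is dominant. We may assume that $\Delta$ is defined over $\OO$ and that $\Delta(x)=1$. If $xua=p\kappa$ has exponent $(\lambda,\nu)$, then
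$$
l(\lambda,\nu):=\langle\theta,\lambda\rangle-\langle\omega,\nu\rangle=\mathrm{val}\,\Delta(\kappa)\ge0.
$$
The form $l$ is also non-negative on the exponents of $d_B$ and $d_Q$. By the Lie-Kolchin theorem such a $\Delta$ exists for each antidominant $\omega$. Taking generators of the monoid of these characters, we get $l_1,\dots,l_n$, and (2) follows.

The open orbit is isomorphic to $V\times T/S$, so it is affine and its complement is a divisor. Thus we may choose $\Delta=\Delta_0$ with this complement as its zero set. Let $l_0$ be the corresponding form. The condition $\mathrm{val}\,\Delta_0(\kappa)\le j$ defines a compact subset of $X(\kk)$ inside the open orbit. For $j=0$ it is the set of $\mathfrak o$-points of this orbit, which contributes $1$.

It remains to check that $l_0>0$ on the exponents of $d_Q$ and $d_B$. If $\omega$ vanished on a simple coroot outside $L$, then $\Delta_0$ would be equivariant under a larger parabolic subgroup, and the open orbit would contain a complete curve. If $\theta$ vanished on a simple coroot $\check\alpha$, then the open orbit would be stable under $P_\alpha U$, where $P_\alpha\supset B$ is the corresponding minimal parabolic subgroup. The stabilizer $Y$ of $Qx$ in $P_\alpha U$ would then satisfy $Y/S\cong\mathbb P^1$. This is impossible, since a connected group whose Borel subgroup is a torus is equal to that torus.
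\end{proof}

\subsection{Passing to Positive Characteristic}
We use the following consequence of motivic integration (\cite{C-L}, Sec.~9). Suppose that a formula in the Denef-Pas language, with coefficients in $\OO$, defines a family of bounded subsets of $\kk^n$ indexed by tuples of integers. Then, outside finitely many residue characteristics, the volumes of all these sets depend only on the residue field of $\kk$, as an $\OO$-algebra.

\begin{lemma}\label{lem3}
Let $\F_q$ be the residue field of a place $v$ outside a suitable finite set. There are unique integers $m_\sigma(\gamma,c)$, zero unless $l_0(\gamma)>0$, with only finitely many nonzero for each value of $l_0(\gamma)$, such that for all $n\ge1$ the series $J^*_\sigma$ over $\F_{q^n}((\varpi))$ is
\begin{equation}\label{loc2}
\prod_{\gamma,c}(1-c^nz^\gamma)^{-m_\sigma(\gamma,c)}.
\end{equation}
The series does not depend on $\psi$, and over $F_v$ it is given by \eqref{loc2} with $n=1$.
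\end{lemma}
\begin{proof}
For $\epsilon\in\mathfrak o^*$, conjugate $u$ by $h_e(\epsilon)$ in \eqref{loc1}. This multiplies $\ell$ by $\epsilon$, and replaces $x$ by the base point $xh_e(\epsilon)$. Hence $J_\sigma$ does not depend on $\psi$. Averaging over $\epsilon$, we may replace $\psi^{-1}(\ell(u))$ by $1$, $-1/(q-1)$ or $0$, according as $\mathrm{val}\,\ell(u)$ is $\ge0$, $=-1$ or $<-1$. For antidominant $\omega$, the integer $\langle\omega,\nu(h)\rangle$ is the minimum of the valuations at $h$ of finitely many regular functions. So the coefficients of $J_\sigma$ are expressed by volumes in a definable family, and they agree for $F_v$ and $\F_q((\varpi))$.

Fix an exponent $\gamma$. Regular functions on the open orbit have powers of $\Delta_0$ as denominators. Thus, over $\F_{q^n}((\varpi))$, the coordinates of the points with exponent $\gamma$ have poles of order bounded independently of $n$. Both this set and the residue of $\ell(u)$ are described by finitely many Laurent coefficients. The coefficient of $z^\gamma$ is therefore a fixed half-integral power of $q^n$ times an exponential sum over the $\F_{q^n}$-points of a constructible set defined over $\F_q$. By the Grothendieck trace formula, it has the form $\sum_ia_ic_i^n$, with $a_i\in\Z$ and $c_i\in\C^*$.

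In other words, there is a unique series ${\bf J}^*_\sigma$, with coefficients in the group ring $\Z[\C^*]$ and constant term $1$, which gives $J^*_\sigma$ over $\F_{q^n}((\varpi))$ under $[c]\mapsto c^n$. By induction on $l_0$, it factors uniquely as $\prod(1-[c]z^\gamma)^{-m_\sigma(\gamma,c)}$.
\end{proof}

We fix such a $v$ from now on. Let $\mathcal C_\sigma$ be the set of nonempty positive rational combinations of the nonzero exponents of ${\bf J}^*_\sigma$. It contains every $\gamma$ which occurs in \eqref{loc2}, and $l_0>0$ on it. Also, $\mathcal C_{w\sigma}=w\mathcal C_\sigma$.

\begin{lemma}\label{lem4}
No element of $\Lambda$ lies in $\mathcal C_\sigma$ for all admissible $\sigma$.
\end{lemma}
\begin{proof}
If $(\lambda,\nu)$ does, then so do its $W_0$-translates, and hence their average, which is $(0,\nu)$. By Lemma \ref{lem2}, $\nu$ is both $P$-positive and $\bar P$-positive. Thus $\nu=0$, contradicting $l_0>0$.
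\end{proof}

\section{The Basic Identity over an Elliptic Curve}\label{basic}
Let $\qq=q^r$, let $C$ be an elliptic curve over $\F_\qq$, and let $K$ be its function field. In this section $\A$ denotes the Adeles of $K$, and all groups are obtained from $\OO$ through $\F_q\subset K$. An invariant differential on $C$ gives a character $\psi$ of $K\backslash\A$ which has conductor $\mathfrak o_w$ at every place $w$. With our measures, $K\backslash\A$ has volume one.

Regard a character $\chi$ of $C(\F_\qq)$ as a character of $\mathrm{Pic}(C)$ which is trivial on the origin, and put $L(y,\chi)=\prod_w(1-\chi(w)y^{\deg w})^{-1}$. Then $L(y,\chi)=1$ for $\chi\ne1$, and
\begin{equation}\label{zeta}
L(y,1)=\zeta_C(y)=\frac{(1-\phi y)(1-\qq\phi^{-1}y)}{(1-y)(1-\qq y)},
\end{equation}
where $\phi$ is an eigenvalue of Frobenius. In both cases, $L(y,\chi)=L((\qq y)^{-1},\chi^{-1})$.

Fix a homomorphism $\gamma\mapsto\xi^\gamma$ from $\Lambda$ to the character group of $C(\F_\qq)$, and pull it back to $\tilde\Lambda$. At each place $w$ we substitute $\xi^\gamma(w)z^{\deg(w)\gamma}$ for $z^\gamma$, and then take the product over all $w$. We keep the notation $f_Q,f_B,d_Q,d_B$ for the resulting global objects, and we write $\mathcal J_\sigma$ for the product of the $J^*_\sigma$. By Lemma \ref{lem3},
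\begin{equation}\label{glob1}
\mathcal J_\sigma=\prod_{\gamma\,:\,\xi^\gamma=1}\ \prod_c\zeta_C(c^rz^\gamma)^{m_\sigma(\gamma,c)}.
\end{equation}

For a finite list $\Sigma$ of pairs $(\eta,b)\in\tilde\Lambda\times\frac12\Z$, denote
$$
D_\Sigma=\prod_{(\eta,b)\in\Sigma,\ \xi^\eta=1}(1-\qq^bz^\eta).
$$
We call $\Sigma$ {\sl standard} if it is independent of $r,C,\xi$, and each $\eta$ has its image in $\Xi$.

\subsection{Eisenstein Series}
Let $E_Q(h)=\sum_{\delta\in Q(K)\backslash H(K)}f_Q(\delta h)$. Since $X(K)$ has finitely many points of bounded height, each coefficient of this series is a finite sum, uniformly for $h$ in a compact set. Define $E_B$ on $G(\A)$ similarly.

\begin{lemma}\label{lem5}
There is a standard list $\Sigma_H$ such that $D_{\Sigma_H}d_Q$ is a Laurent polynomial, and $\Phi_H(h)=D_{\Sigma_H}d_QE_Q(h)$ is, for each $h$, a Laurent polynomial independent of $Q$. Likewise, there is a standard list $\Sigma_G$ such that $D_{\Sigma_G}d_B$ and $\Phi_G(g)=D_{\Sigma_G}d_BE_B(g)$ are Laurent polynomials, the latter independent of $B$.
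\end{lemma}
\begin{proof}
We prove the first assertion for any split semisimple group and all parabolic subgroups with a given Levi part $L$. This includes the second assertion.

Up to a constant, $E_Q$ is an iterated residue of a Borel Eisenstein series. Hence it is a rational function of $z$ (\cite{H}), and its cuspidal support lies on the Borel subgroup. An automorphic form with this cuspidal support vanishes if its constant term along the Borel subgroup does (\cite{M-W}, Sec.~I.3). This applies also to leading Laurent coefficients along a polar divisor. So it suffices to prove the assertions for this constant term.

Fix a Borel subgroup $B_L$ of $L$, with half sum of roots $\rho_L$, and a split maximal torus in it. For a root $\beta$ outside $L$, put
$$
y_\beta=\qq^{\langle\rho_L,\check\beta\rangle}z^{\check\beta},\qquad
c_\beta=\frac{L(y_\beta,\xi^{\check\beta})}{L(\qq^{-1}y_\beta,\xi^{\check\beta})}.
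$$
Then $c_\beta c_{-\beta}=1$. By the Gindikin-Karpelevich formula, the constant term is a sum over the Borel subgroups $B_H$ of $H$ with $B_H\cap L=B_L$. The term of $B_H$ is a character, independent of $Q$, multiplied by
$$
c(Q,B_H)=\prod_{\beta\ \text{in}\ Q,\ \beta\ \text{not in}\ L\ \text{or}\ B_H}c_\beta.
$$

The subspace of $\hat{\mathfrak u}_Q$ which corresponds to these $\beta$ is stable under the lowering operator of the principal $\mathfrak{sl}_2$. Decompose it into graded Jordan strings. Along each string the product of the $c_\beta$ telescopes to a ratio of two $L$-factors. The last vectors of the strings are linearly independent lowest weight vectors in $\hat{\mathfrak u}_Q$, so the denominators are distinct factors of $d_Q$. Thus $d_Qc(Q,B_H)$ is a product of factors $L(\qq^bz^{\check\beta},\xi^{\check\beta})$, taken from a list independent of $r,C,\xi$. By \eqref{zeta}, one standard list clears all their poles. One of these products is $d_Q$ itself.

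Let $Q'$ be another parabolic subgroup with Levi part $L$. Then $c(Q,B_H)/c(Q',B_H)$ is the product of the $c_\beta$ over the roots of $Q$ which are not roots of $Q'$. These roots form complete $\mathfrak{sl}_2$-modules. An irreducible one, of dimension $n$ and degree $\nu$, contributes
$$
\frac{L(\qq^{(n-1)/2}z^\nu,\xi^\nu)}{L(\qq^{-(n+1)/2}z^\nu,\xi^\nu)}=
\frac{L(\qq^{-(n+1)/2}z^{-\nu},\xi^{-\nu})}{L(\qq^{-(n+1)/2}z^\nu,\xi^\nu)}.
$$
Hence the ratio is $d_{Q'}/d_Q$, as required.
\end{proof}

\subsection{The Unfolding}
We prove
\begin{theorem}\label{th3}
There is a standard list $\Sigma$ such that the formal series $D_\Sigma\mathcal J_\sigma$, with exponents in $\Lambda$, is the same for all admissible pairs $\sigma$.
\end{theorem}
\begin{proof}
Each coefficient of $E_B$ is obtained by summing a compactly supported function on $B(K)\backslash G(\A)$. Since $D_{\Sigma_G}d_B$ is a Laurent polynomial, each coefficient of $\Phi_G$ has compact support on $G(K)\backslash G(\A)$. Therefore the following analog of \eqref{int1} is a well defined formal series, with exponents in $\tilde\Lambda$:
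$$
\mathcal I=\int\limits_{G(K)\backslash G(\A)}\ \int\limits_{U(K)\backslash U(\A)}\Phi_G(g)\Phi_H(ug)\psi^{-1}(\ell(u))\,du\,dg.
$$
It does not depend on $\sigma$. Unfolding $E_B$, we get $\mathcal I=(D_{\Sigma_G}d_B)(D_{\Sigma_H}d_Q)\mathcal P$, where
\begin{equation}\label{unf1}
\mathcal P=\int\limits_{T(K)\backslash T(\A)}\ \int\limits_{V(K)\backslash V(\A)}E_Q(ua)\psi^{-1}(\ell(u))\delta_B^{-1}(a)f_B(a)\,du\,da.
\end{equation}
Each coefficient of \eqref{unf1} is the integral of a finite sum over a compact set. We may therefore write $\mathcal P=\sum_y\mathcal P_y$, over the $R(K)$-orbits in $X(K)$, with finitely many orbits contributing to each coefficient.

The $K$-points of the open orbit form one $R(K)$-orbit, with stabilizer $S(K)$. Its contribution is an integral over $V(\A)\times S(K)\backslash T(\A)$. By (A2), the coefficient of $z^{\tilde\gamma}$ in this contribution equals the coefficient of $z^\gamma$ in $\prod_wJ_\sigma$, times the volume of $S(K)\backslash S(\A)^1$. Here $\gamma$ is the image of $\tilde\gamma$ in $\Lambda$.

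Now let $y=Qh$ lie outside the open orbit. Then $\mathcal P_y$ is obtained by summing, over $T(K)$ modulo the image of $R_y(K)$, the translates of the function
$$
\mathcal F_y(a)=\int\limits_{V_y(K)\backslash V(\A)}f_Q(hua)\psi^{-1}(\ell(u))\,du,
$$
and integrating as in \eqref{unf1}. The function $f_Q(h\,\cdot)$ is left invariant under $V_y(\A)$. Hence $\mathcal F_y=0$ if $d\ell$ is nonzero on the Lie algebra of $V_y$, and in particular on the strata of type (a). Otherwise $y$ lies in a stratum of type (b), and $\mathcal F_y$ is an integral over $V_y(\A)\backslash V(\A)$. Moving $y$ by an element of $V(K)$, we may assume that it is fixed by $\lambda$. Put $\eta=(\lambda,\nu)$. For an idele $\epsilon$, change $a$ to $\lambda(\epsilon)a$ and conjugate $\lambda(\epsilon)$ to the left. We obtain
$$
\mathcal P_y=\xi^\eta(\epsilon)\left(\qq^bz^\eta\right)^{\deg\epsilon}\mathcal P_y.
$$
Here $b\in\frac12\Z$ comes from $\delta_Q^{1/2}$, $\delta_B^{1/2}$ and the weights of $\lambda$ on $\mathfrak v/\mathfrak v_y$, so it lies in a fixed finite set. Taking $\deg\epsilon=0$, we see that $\mathcal P_y=0$ if $\xi^\eta\ne1$. If $\xi^\eta=1$, then $(1-\qq^bz^\eta)\mathcal P_y=0$.

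Let $\Sigma_0$ be the list of these pairs $(\eta,b)$, for all admissible $\sigma$, and let $\Sigma$ be the union of $\Sigma_0,\Sigma_G,\Sigma_H$. Then $D_{\Sigma_0}\mathcal I$ is the volume above times the pull back of $D_\Sigma\mathcal J_\sigma$ to $\tilde\Lambda$. This proves the theorem.
\end{proof}

\section{Proof of Theorem \ref{th1}}\label{proof}
We first show that any direction in $\Lambda$ can be isolated, on many curves.

\begin{lemma}\label{lem6}
Let $0\ne\gamma\in\Lambda$, and let $\Omega\subset\Lambda\setminus\Z\gamma$ be finite. For all large $r$ there are pairs $(C,\xi)$ over $\F_{q^r}$ with $\xi^\gamma=1$ and $\xi^{\gamma'}\ne1$ for all $\gamma'\in\Omega$. The number of values of $\phi$ obtained from such pairs tends to infinity with $r$.
\end{lemma}
\begin{proof}
Choose a basis $\gamma_0,\gamma_1,\dots$ of $\Lambda$ with $\gamma=j\gamma_0$, $j>0$. Every integer $a$ prime to $q$, with $|a|<2q^{r/2}$, is the trace of Frobenius of an elliptic curve over $\F_{q^r}$ (\cite{W}, Theorem 4.1). The number of such $a$ with $a\equiv q^r+1$ modulo $j^2$ tends to infinity. For these curves $j^2$ divides the order of $C(\F_{q^r})$. This group has two generators, so it has a character of order $j$. Take this character to be $\xi^{\gamma_0}$.

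Let $\gamma'=\sum n_i\gamma_i\in\Omega$. If $n_i=0$ for all $i\ge1$, then $j\nmid n_0$ and $\xi^{\gamma'}\ne1$. If $n_i\ne0$ for some $i\ge1$, then $\xi^{\gamma'}=1$ for a proportion of at most $n_i^2/|C(\F_{q^r})|$ of the choices of $\xi^{\gamma_1},\xi^{\gamma_2},\dots$. For large $r$, some choice avoids all of $\Omega$.
\end{proof}

\subsection{The Product is Finite}\label{fin}
We claim that $m_\sigma(\gamma,c)=0$ unless $\Z\gamma$ meets $\Xi$.

Assume that $\Z\gamma$ does not meet $\Xi$. We may assume that $\gamma\in\mathcal C_\sigma$. Let $\Omega$ consist of $\Xi$ and of all $\gamma'\ne\gamma$ which occur in \eqref{loc2} with $l_0(\gamma')\le l_0(\gamma)$. Choose $(C,\xi)$ by Lemma \ref{lem6}. Then $D_\Sigma=1$. By \eqref{glob1}, the coefficient of $z^\gamma$ in $\mathcal J_\sigma$ is
\begin{equation}\label{pf1}
|C(\F_{q^r})|\sum_cm_\sigma(\gamma,c)c^r.
\end{equation}
By Lemma \ref{lem4}, there is $\sigma'$ with $\gamma\notin\mathcal C_{\sigma'}$, so $z^\gamma$ does not occur in $\mathcal J_{\sigma'}$. Theorem \ref{th3} shows that \eqref{pf1} vanishes. This holds for all large $r$, and the claim follows.

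Only finitely many $\gamma$ have a multiple in $\Xi$. Hence the product \eqref{loc2} is finite, and the $\gamma$ in it lie in a set independent of $v$.

\subsection{The Exponents}
Fix $\gamma\ne0$ and $c\in\C^*$. Let $\Omega$ consist of the elements outside $\Z\gamma$ which lie in $\Xi$ or occur in \eqref{loc2} for some $\sigma$. Let $r$ be a large prime, so that raising to the $r$-th power is injective on the finite set formed by $c$, $(qc)^{-1}$ and all the constants occurring in the products \eqref{loc2}. Choose $(C,\xi)$ by Lemma \ref{lem6}, and put $y=z^\gamma$. Then $D_\Sigma$ is a Laurent polynomial $D(y)$, independent of $C$, and $\mathcal J_\sigma$ is an expansion of the rational function
\begin{equation}\label{pf2}
A_\sigma(y)=\prod_{j\ne0}\prod_{c'}\zeta_C({c'}^ry^j)^{m_\sigma(j\gamma,c')}.
\end{equation}
For each $\sigma$ all the $j$ which occur have the same sign, and the expansion is in powers of $y$ or of $y^{-1}$ accordingly.

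Apply Lemma \ref{lem4} to $-\gamma$ and to $\gamma$. We find that one $\mathcal J_\sigma$ is a power series in $y$, and one is a power series in $y^{-1}$. By Theorem \ref{th3}, the common series $D\mathcal J_\sigma$ is then a Laurent polynomial. Thus $A_\sigma=A$ is independent of $\sigma$, and its poles in $\C^*$ are zeros of $D$.

Consider the point $y_0=(\phi c^r)^{-1}$. By \eqref{zeta}, the factor of $(j,c')$ in \eqref{pf2} is finite and nonzero at $y_0$ unless
$$
{c'}^rc^{-jr}\phi^{-j}\in\{1,\ q^{-r},\ \phi^{-1},\ q^{-r}\phi\}.
$$
This holds identically in $\phi$ only for $(j,c')=(1,c)$ and $(j,c')=(-1,(qc)^{-1})$. All other cases, and the equation $D(y_0)=0$, exclude a number of values of $\phi$ which is bounded independently of $r$. By Lemma \ref{lem6} we can avoid them. Then
$$
m_\sigma(\gamma,c)+m_\sigma(-\gamma,(qc)^{-1})=\mathrm{ord}_{y_0}A\ge0.
$$
The right hand side is independent of $\sigma$, which proves part (2) of the theorem. At most one of $\pm\gamma$ lies in $\mathcal C_\sigma$, so at most one term on the left is nonzero. Hence all the $m_\sigma$ are non-negative.

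Finally, assume that $m_\sigma(\gamma,c)>0$. The factor $\zeta_C(c^ry)$ has a pole at $y=c^{-r}$. Since all exponents are non-negative, this pole can only be cancelled by a zero of some $\zeta_C({c'}^ry^j)$. That again excludes a bounded number of values of $\phi$. Avoiding them, we get $D(c^{-r})=0$. Thus $c^{jr}=q^{br}$, for some $j\ne0$ and $b\in\frac12\Z$. Together with Lemma \ref{lem3}, this completes the proof of Theorem \ref{th1}.

\section{Examples: Doubling Integrals}
\subsection{Proof of Theorem \ref{th2}}
Let $B_1=T_1N_1$ be a Borel subgroup of $G_1$, with opposite $\bar B_1=T_1\bar N_1$. Take $B=\bar B_1\times B_1$, and let $S$ be the diagonal copy of $T_1$. Identify $T/S$ with $T_1$ through the second factor. Then $W_0$ is the Weyl group $W_1$ of $G_1$, which has no nonzero fixed vector.

The $R$-orbits in $QxGU$ are represented by $Qx(1,w)$, for $w\in W_1$. For $w=1$ we get the open orbit, with stabilizer $S$. Condition (A2) holds because $G_1$ has no nontrivial characters. For $w\ne1$, the stabilizer contains the torus $\{(a,w^{-1}aw)\}$, which has a cocharacter of type $(\lambda,0)\ne0$. Thus $(B,P)$ and $(B,\bar P)$ are admissible.

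Let $\mathcal F(g)$ be the inner integral in \eqref{int3}, without the factor $\omega_\pi(g)$. Since the diagonal fixes $Qx$, it is bi-invariant under $G_1(\mathfrak o)$. The orbit $QxGU$ is isomorphic to $U\times G_1$, so it is affine. Its complement is the zero set of a function $\Delta$ as in Lemma \ref{lem2}, with $\theta$ trivial. Hence the coefficient of each $z^\nu$ in $\mathcal F$ has compact support, and $Z_Q$ is the Satake transform of $\mathcal F$, coefficient by coefficient. In particular, $Z_Q$ is $W_1$-invariant. By the Iwasawa decomposition and the Gindikin-Karpelevich formula,
$$
J_\sigma=\int\limits_{\bar N_1}\int\limits_{T_1}\int\limits_{N_1}\mathcal F(\bar n^{-1}na)\delta_{B_1}^{-1/2}(a)z^{\lambda(a)}\,dn\,da\,d\bar n
=Z_Q\int\limits_{\bar N_1}f_{B_1}(\bar n)\,d\bar n=Z_Q\prod_{\alpha>0}\frac{1-q^{-1}z^{\check\alpha}}{1-z^{\check\alpha}}.
$$
Since $d_B=\prod_{\alpha>0}(1-q^{-1}z^{\check\alpha})^{-2}$, we get
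\begin{equation}\label{dou1}
d_QZ_Q=J^*_\sigma\prod_{\alpha>0}(1-z^{\check\alpha})(1-q^{-1}z^{\check\alpha}).
\end{equation}
This holds over every $\F_{q^n}((\varpi))$. Thus $d_QZ_Q$ has a finite factorization as in Lemma \ref{lem3}. Its exponents $m'_Q((\lambda,\nu),c)$ agree with $m_\sigma$ when $\nu\ne0$.

By uniqueness of the factorization, $m'_Q$ is $W_1$-invariant. If $m'_Q((\lambda,\nu),c)\ne0$, average over $W_1$ and apply Lemma \ref{lem2}. We find that $\nu$ is nonzero and $Q$-positive. Hence $m'_Q\ge0$ everywhere. For fixed $(\nu,c)$, the function $\lambda\mapsto m'_P((\lambda,\nu),c)$ is the weight multiplicity function of a virtual representation $\rho_{\nu,c}$. This gives \eqref{int4}. A nonzero $\nu$ cannot be both $P$-positive and $\bar P$-positive, so part (2) of Theorem \ref{th1} reduces to $m'_P(\gamma,c)=m'_{\bar P}(-\gamma,(qc)^{-1})$. This is the last assertion of the theorem.

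\subsection{The Integral of Piatetski-Shapiro and Rallis}
We show how the theorem reduces \eqref{int0} to its first order term. Let $G_1=Sp(W)$, with $\dim W=2k$, let $H=Sp(W\oplus W^-)$ and $e=0$, and let $P$ be the Siegel parabolic subgroup. Write $t=q^{-s}$ for the monomial of $1\in\Lambda_L=\Z$. Then $d_P$ is the denominator in \eqref{int0}.

A Lagrangian subspace outside the open $G$-orbit meets $W$ in a nonzero isotropic subspace $I$. Moving it by $B$, we may assume that $I$ is spanned by weight vectors. The Lagrangian is then fixed by the cocharacter of $G_1\times1$ which scales one of these vectors, and its dual vector inversely. So we may choose the strata of Sec.~\ref{adm} such that $\Xi$ consists of elements
$$
(\lambda,0),\qquad(\pm\varepsilon_i,\pm1),\qquad(0,\pm1),\qquad(0,\pm2),
$$
where $\varepsilon_1,\dots,\varepsilon_k$ is the standard basis of $X_*(T_1)$. By Sec.~\ref{fin}, every factor of \eqref{int4} is either of degree one in $t$, or of the form $(1-ct^2)^{-1}$.

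On the double coset of $\varpi^\lambda$, with $\lambda$ dominant, $\mathcal F$ equals $(q^{-k-1/2}t)^{\lambda_1+\dots+\lambda_k}$. The Satake transform of the double coset of $\varpi^{\varepsilon_1}$ is $q^k\,\mathrm{tr}\,\mathrm{St}(t_\pi)-1$, where $\mathrm{St}$ is the standard representation of $SO_{2k+1}(\C)$. Hence the coefficient of $t$ in $d_PZ_P$ is $q^{-1/2}\,\mathrm{tr}\,\mathrm{St}(t_\pi)$. This holds for every $q$, so the factors of degree one give exactly $L(\pi,s+\frac12)$.

Since $\bar P$ is conjugate to $P$, the constants $c$ in the factors $(1-ct^2)^{-1}$ are permuted by $c\mapsto(qc)^{-1}$. If there were such a factor, $d_PZ_P$ would have a pole with $|t|\le q^{1/4}$. But for tempered $\pi$ we have $\omega_\pi(\varpi^\lambda)\ll q^{-(1-\epsilon)\langle\rho,\lambda\rangle}$, and $\langle\rho,\lambda\rangle\le k\sum\lambda_i$. So $Z_P$ converges for $|t|<q^{1/2}$, where $d_P$ is also holomorphic. There is no such factor, and \eqref{int0} follows.

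\subsection{The Generalized Doubling Integrals}
We check that the integrals of \cite{C-F-G-K} for $Sp_{2k}\times GL_n$, which are the starting point of \cite{G-S}, satisfy our assumptions. Here $H=Sp_{4nk}$, and $e$ corresponds to the partition $((2n-1)^{2k},1^{2k})$. The group $U$ is the unipotent radical of a parabolic subgroup with Levi part $M=GL_{2k}^{n-1}\times Sp_{4k}$. At an unramified place the Speh representation $\Delta(\tau,2k)$ is a constituent of a representation induced from a character of $GL_{2k}^n$. So we take $P$ with Levi part $GL_{2k}^n$.

The open $MU$-orbit in $P\backslash H$ is the product of $U$ and the Lagrangian Grassmannian of $Sp_{4k}$. On the second factor $G$ acts as in the previous example. Hence there is an open $GU$-orbit with diagonal stabilizer.

The group $P$ is the Jacobson-Morozov parabolic subgroup of the even orbit $((2n)^{2k})$. Therefore $T^*(P\backslash H)$ maps birationally onto the closure of this orbit, which contains $e$. The only minimal degeneration of the orbit is $((2n)^{2k-1},2n-2,2)$ for $n>1$, and $(2^{2k-1},1^2)$ for $n=1$. By the criterion of Kraft and Procesi \cite{K-P}, the closure is normal. Zariski's main theorem now gives (C). Finally, $\bar P$ is conjugate to $P$. Thus Theorem \ref{th2} applies, and no other $GU$-orbit had to be examined.

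\end{document}
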